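\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm}

\newcommand\AAA{\mathbb{A}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\calE{\mathcal{E}}
\newcommand\calO{\mathcal{O}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Uniformization of affine varieties]{Uniformization of affine
varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth affine variety of dimension $n$ over a perfect field of
positive characteristic shares a finite \'etale cover with affine $n$-space if
and only if its Chern classes are torsion, and that it does so up to universal
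homeomorphism if and only if its top Chern class is torsion. Consequently, all
smooth connected affine $n$-folds over a finite field have the same universal
cover up to perfection, and their fundamental groups are commensurable.
\end{abstract}

\maketitle

\section{Introduction}

Affine space is simply connected over the complex numbers, but in
characteristic $p>0$ its \'etale covers are plentiful enough to describe every
smooth variety locally. Extending an argument for curves found in \cite{katz},
Kedlaya \cite{ked1, ked2} proved that each point of a smooth $n$-fold has a
Zariski open neighborhood which is finite \'etale over $\AAA^n$. Achinger
\cite{ach} showed that any affine open set with \'etale coordinates will serve,
and used this in his proof that connected affine $\FF_p$-schemes are $K(\pi,1)$
spaces. For curves there is also a global statement, in which no points are
discarded: by a theorem of Tamagawa \cite{tam}, any two smooth connected affine
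curves over $\overline{\FF}_p$ have a common finite \'etale cover.

Here we settle the global problem in all dimensions and over all perfect
fields, by determining which smooth affine varieties have the same universal
cover as $\AAA^n$. The problem has two forms, according to whether one keeps
track of the smooth structure or only of the \'etale topology.

\begin{theorem} \label{thm:main}
Let $X$ be a smooth connected affine variety of dimension $n \geq 1$ over a
perfect field $k$ of characteristic $p>0$. Let $c_i(X) \in \CH^i(X) \otimes \QQ$
denote the Chern classes of its cotangent bundle.
\begin{enumerate}
\item[(a)]
The varieties $X$ and $\AAA^n_k$ have a common finite \'etale cover if and only
if $c_1(X) = \cdots = c_n(X) = 0$.
\item[(b)]
There is a diagram of connected $k$-varieties
\[
X \longleftarrow X' \stackrel{h}{\longleftarrow} Y \longrightarrow \AAA^n_k,
\]
in which $h$ is a universal homeomorphism and the other two maps are finite
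\'etale and surjective, if and only if $c_n(X) = 0$.
\end{enumerate}
\end{theorem}

Over a finite field the condition in (b) is automatic, and we obtain a
uniformization theorem. By the universal cover of a connected variety we mean
the inverse limit of its pointed connected finite \'etale covers.

\begin{cor} \label{cor:finite}
Let $X_1$ and $X_2$ be smooth connected affine varieties of the same dimension
over an algebraic extension of $\FF_p$. Then the universal covers of $X_1$ and
$X_2$ have isomorphic perfections, and the \'etale fundamental groups of $X_1$
and $X_2$ have isomorphic open subgroups.
\end{cor}

Over any perfect field, part (a) applies to every smooth complete intersection
in an affine space, and part (b) applies to $X \times \AAA^1$ for every smooth
affine $X$. For $n=1$ and $k = \overline{\FF}_p$, part (a) recovers Tamagawa's
theorem. That theorem does not extend verbatim to any $n \geq 2$. Indeed, if
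$C \subset \PP^1 \times \PP^1$ is a smooth curve of bidegree $(1,2)$, then the
canonical class of $((\PP^1 \times \PP^1) \setminus C) \times \AAA^{n-2}$ has
infinite order, so the map $h$ in (b) cannot be an isomorphism.

Tamagawa's work is an unramified version of the Rumely--Moret-Bailly theory of
integral points, which requires a base of dimension one. We instead apply the
method of Kedlaya and Achinger to auxiliary families $V \to X$ whose sections
are the objects we want, such as bases of a vector bundle or systems of
\'etale coordinates. Once $V$ is made finite \'etale over $X \times \AAA^m$, the
preimage of $X \times \{0\}$ is a finite \'etale cover of $X$ on which the
object exists. This leads to (a). For (b), we use purely inseparable covers to
change the Chern roots of the cotangent bundle one at a time, until (a) applies.

\section{Proof of the Theorem}

We fix some terminology. Varieties may be disconnected, but smooth varieties
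have pure dimension and vector bundles have constant rank. A \emph{cover} is a
finite \'etale surjective morphism. A \emph{topological cover} is a composite of
covers and universal homeomorphisms between smooth connected affine
$k$-varieties. Since covers descend along universal homeomorphisms
\cite[IX, 4.10]{sga1}, any topological cover is a single universal homeomorphism
followed by a single cover. Bundles and classes keep their names when pulled
back, and a statement holds ``on a cover'' if it holds after pullback to some
cover. We write $F$ for the absolute Frobenius, and $A^*(X)$ for
$\CH^*(X) \otimes \QQ$. Our reference for intersection theory is \cite{ful}.

The conditions in Theorem~\ref{thm:main} are easily seen to be necessary. A
topological cover is finite and flat, so pullback along it is injective on
$A^*$ by the projection formula. Covers preserve the cotangent bundle, which
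gives the necessity in (a). If $h: Y \to X'$ is a universal homeomorphism of
smooth connected $n$-folds, then the flat pullback of the diagonal of $X'$
along $h \times h$ is a positive multiple of the diagonal of $Y$. By the
self-intersection formula, $h^* c_n(X')$ is the same multiple of $c_n(Y)$. Thus
for every topological cover $Y \to X$,
\begin{equation} \label{eq:euler}
c_n(X) = 0 \quad \Longleftrightarrow \quad c_n(Y) = 0,
\end{equation}
which gives the necessity in (b).

For sufficiency it is enough to treat one component of $X$ over the algebraic
closure of $k$. The resulting diagram is then defined over a finite extension
of $k$, and such an extension is \'etale. So from now on $k$ is algebraically
closed. There are five steps, of which the first two prove (a).

\subsection*{Step 1: Adding $p$-th powers}

Call a morphism $V \to S$ of smooth affine varieties \emph{admissible} if it is
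smooth and surjective, of some relative dimension $m$, and there is a finite
$S$-morphism $V \to \AAA^m_S$. Any cover of $V$ is then also admissible over
$S$. By Noether normalization, every nonempty smooth affine variety is
admissible over $\Spec k$.

Our first lemma is due to Achinger \cite{ach} for $S = \Spec k$. The underlying
device, that adding a $p$-th power to a function leaves its differential alone,
is also the basis of \cite{ked2}.

\begin{lemma} \label{lem:perturb}
Let $V \to S$ be admissible of relative dimension $m$, and suppose there is an
\'etale $S$-morphism $V \to \AAA^m_S$. Then there is an $S$-morphism
$V \to \AAA^m_S$ which is a cover. In particular, $V \to S$ has a section on a
cover of $S$.
\end{lemma}
\begin{proof}
Write $S = \Spec R$. Let $(g_1, \dots, g_m)$ define an \'etale morphism and
$(\phi_1, \dots, \phi_m)$ a finite one. Each $g_i$ satisfies a monic equation of
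some degree $d$ whose coefficients are polynomials over $R$ in the $\phi_j$.
Let $q>1$ be a power of $p$ exceeding the degrees of all of these coefficients,
and put
\[
f_i = g_i + \phi_i^q.
\]
Since $df_i = dg_i$, the morphism $f = (f_1, \dots, f_m)$ is \'etale.
Substituting $f_i - \phi_i^q$ for $g_i$ in its equation expresses $\phi_i^{qd}$
as a polynomial of total degree less than $qd$ in the $\phi_j$, with
coefficients in $R[f_i]$. Hence $R[f, \phi]$ is a finite $R[f]$-module. As
$\calO(V)$ is finite over $R[\phi]$, the morphism $f$ is finite. Its image is
open and closed and meets every fibre of $\AAA^m_S \to S$, so $f$ is surjective.
Finally, the preimage of the zero section is a cover of $S$ contained in $V$.
\end{proof}

The following consequence is our main source of covers.

\begin{lemma} \label{lem:basis}
Let $S = \Spec R$ be a smooth affine variety, let $q$ be a power of $p$, and let
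$b_1, \dots, b_N$ generate the $R$-module $R^r$. Then there are a cover
$\Spec R' \to S$ and elements $a_{ij} \in R'$ such that the vectors
\[
\sum_{j=1}^N a_{ij}^q b_j \qquad (i = 1, \dots, r)
\]
form a basis of $(R')^r$.
\end{lemma}
\begin{proof}
Let $M$ be the $N \times r$ matrix with rows $b_j$, and choose $M'$ with
$M'M = 1$. The matrices
\[
\begin{pmatrix} M & 1 - MM' \\ 0 & M' \end{pmatrix}, \qquad
\begin{pmatrix} M' & 0 \\ 1 - MM' & M \end{pmatrix}
\]
are inverse to each other. So after appending $r$ zero vectors to the $b_j$, we
may assume that $M$ consists of the first $r$ columns of some $C \in \GL_N(R)$.

Regard $\AAA^{rN}_S$ as the space of $r \times N$ matrices $a = (a_{ij})$, and
write $a^{(q)} = (a_{ij}^q)$. The $S$-morphism $a \mapsto a^{(q)} C$ from
$\AAA^{rN}_S$ to itself is finite and surjective. Let $V$ be the open set on
which $a^{(q)} M$ is invertible. It is the preimage under this morphism of
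\[
S \times \GL_r \times \AAA^{r(N-r)}.
\]
By Noether normalization for the $k$-variety $\GL_r \times \AAA^{r(N-r)}$, it
follows that $V \to S$ is admissible. The inclusion $V \subseteq \AAA^{rN}_S$ is
\'etale, so Lemma~\ref{lem:perturb} provides a section of $V$ on a cover of $S$.
\end{proof}

For a line bundle $L$ on a smooth variety, $L^p = F^* L$ has a canonical
connection $\nabla$, given locally by $\nabla(a \ell^p) = da \otimes \ell^p$.
It commutes with \'etale pullback.

\begin{cor} \label{cor:basis}
Let $V$ be a smooth affine variety.
\begin{enumerate}
\item[(i)]
If $E$ is a vector bundle on $V$ and $F^{e*} E$ is trivial for some $e \geq 0$,
then $E$ is trivial on a cover.
\item[(ii)]
If $V \to S$ is a smooth morphism and $\Omega_{V/S}$ is trivial of rank $m$,
then some cover of $V$ has an \'etale $S$-morphism to $\AAA^m_S$.
\item[(iii)]
If $L$ is a line bundle and $\Omega_V \otimes L^p$ has a nowhere vanishing
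section, then on a cover there is a section $s$ of $L^p$ such that $\nabla s$
vanishes nowhere.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), choose sections $v_j$ generating $E$, and apply Lemma~\ref{lem:basis}
with $q = p^e$ and $b_j = F^{e*} v_j$. The sections $\sum_j a_{ij} v_j$ pull back
to a basis of $F^{e*} E$, so they form a basis of $E$.

For (ii), take $q = p$ and $b_j = dx_j$, where the $x_j$ generate the
$k$-algebra $\calO(V)$. The functions $\sum_j a_{ij}^p x_j$ define the desired
morphism.

For (iii), the hypothesis gives a surjection
$\lambda: \Omega_V \otimes L^p \to \calO$, as $V$ is affine. Choose sections
$s_j$ of $L^p$ such that the $\nabla s_j$ generate $\Omega_V \otimes L^p$, and
apply the lemma with $r=1$, $q=p$ and $b_j = \lambda(\nabla s_j)$. For
$s = \sum_j a_{1j}^p s_j$, the function $\lambda(\nabla s)$ is a unit.
\end{proof}

\subsection*{Step 2: Bundles with torsion classes}

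This step uses two classical results. The first is Lang's theorem, in the form
given in \cite[\S 4.1]{katz2} and \cite{ls}: if $E$ has rank $r$ and
$\sigma: F^{e*} E \to E$ is an isomorphism with $e \geq 1$, then the bases of $E$
fixed by $v \mapsto \sigma(F^{e*} v)$ form an \'etale torsor under
$\GL_r(\FF_{p^e})$. In particular, $E$ is trivial on a cover. The second is
Suslin's theorem \cite{sus}: if $(a_0, \dots, a_r)$ is a unimodular row over a
commutative ring, then $(a_0^{r!}, a_1, \dots, a_r)$ is a row of an invertible
matrix, and so has free kernel.

\begin{lemma} \label{lem:stablyfree}
A stably trivial vector bundle on a smooth affine variety is trivial on a cover.
\end{lemma}
\begin{proof}
Removing trivial summands one at a time, we reduce to the case in which $E$ is
the kernel of a unimodular row $(a_0, \dots, a_r)$ over the coordinate ring $R$.
Write $r! = m p^e$ with $m$ prime to $p$, and put $I = (a_1, \dots, a_r)$, so
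that $a_0$ is a unit modulo $I$.

We first arrange that $a_0$ is an $m$-th power modulo $I$. Choose a power $Q>1$
of $p$ with $Q \equiv 1 \pmod m$, and choose $\alpha \in R$ with
$a_0^{Q+1} + \alpha a_0 + 1 \in I$. The polynomial
\[
P(t) = t^{Q^2} + \alpha t^Q + t
\]
is monic with derivative $1$. After passing to a cover, we may therefore assume
that $\Spec R[t]/(P)$ is a disjoint union of copies of $\Spec R$. Modulo $I$,
the polynomial $P$ is divisible by $t^{Q-1} - a_0$. The latter defines a cover
of $\Spec R/I$ contained in a trivial cover, so it has a root in $R/I$. Hence
$a_0 \equiv u^m \pmod I$ for some $u \in R$.

Elementary operations now carry our row to $(u^m, a_1, \dots, a_r)$. Thus
$F^{e*} E$ is the kernel of $(u^{r!}, a_1^{p^e}, \dots, a_r^{p^e})$, which is
free by Suslin's theorem. We conclude by Corollary~\ref{cor:basis}(i).
\end{proof}

Let $\psi$ denote the endomorphism of $K_0$ induced by $F^*$.

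\begin{lemma} \label{lem:torsion}
Let $E$ be a vector bundle of rank $r$ on a smooth affine variety $V$. If
$[E] - r$ is torsion in $K_0(V)$, then $E$ is trivial on a cover.
\end{lemma}
\begin{proof}
Filter $K_0(V)$ by codimension of support. The morphism $F$ is flat, and if $Z$
is an integral closed subscheme of codimension $i$, then $F^* \calO_Z$ has
support $Z$ and generic length $p^i$. So $\psi$ acts on the $i$-th graded piece
by $p^i$, and
\[
\prod_{i=0}^{\dim V} (\psi - p^i) = 0.
\]
The iterates of $[E] - r$ under $\psi$ therefore generate a finitely generated
torsion group, which is finite. It follows that $\psi^{a+b}[E] = \psi^a[E]$ for
some $a \geq 0$ and $b \geq 1$. For $N$ large, the bundle
$E_1 = F^{a*} E \oplus \calO^N$ then satisfies $F^{b*} E_1 \cong E_1$. By Lang's
theorem, $F^{a*} E$ is stably trivial on a cover. Now apply
Lemma~\ref{lem:stablyfree} and Corollary~\ref{cor:basis}(i).
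\end{proof}

Applying Lemma~\ref{lem:torsion}, Corollary~\ref{cor:basis}(ii) and
Lemma~\ref{lem:perturb} in that order, we obtain the following.

\begin{cor} \label{cor:relative}
Let $V \to S$ be admissible of relative dimension $m$, and suppose that
$[\Omega_{V/S}] - m$ is torsion in $K_0(V)$. Then some cover of $V$ is, over $S$,
a cover of $\AAA^m_S$. In particular, $V \to S$ has a section on a cover of $S$.
\end{cor}

If all the $c_i(X)$ vanish, then $[\Omega_X] - n$ is torsion, because the Chern
character $K_0(X) \otimes \QQ \to A^*(X)$ is an isomorphism. The case
$S = \Spec k$ of Corollary~\ref{cor:relative} thus completes the proof of
Theorem~\ref{thm:main}(a).

\subsection*{Step 3: Roots and splittings}

To prepare for (b), we need to extract roots of line bundles and to decompose
vector bundles into line bundles. With ramified covers this is well known;
compare Bloch and Gieseker \cite{bg}. We must do it without ramification.

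Recall the theorems of Serre and Bass \cite[Chapter IV]{bass}. On an affine
variety of dimension $d$, every class in $K_0$ of rank at least $d$ is the class
of a vector bundle, and two vector bundles of rank greater than $d$ with the
same class are isomorphic. We also use the ring
\[
\Lambda_d = \ZZ[u]/(u-1)^{d+1}, \qquad \psi(u) = u^p.
\]
Each line bundle $L$ on a smooth variety of dimension $d$ defines a
homomorphism $u \mapsto [L]$ from $\Lambda_d$ to $K_0$, commuting with $\psi$.
Call a class in $K_0$ \emph{split} if it is a $\ZZ$-linear combination of
classes of line bundles.

\begin{lemma} \label{lem:roots}
Let $V$ be a smooth affine variety.
\begin{enumerate}
\item[(i)]
If $m$ is prime to $p$, every line bundle on $V$ has an $m$-th root on a cover.
\item[(ii)]
If $x \in K_0(V)$ is split of rank zero, then on a cover we have
$x = \psi(y) - y$ with $y$ split of rank zero.
\end{enumerate}
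\end{lemma}
Part (i) also follows from Achinger's $K(\pi,1)$ theorem, but there is a short
direct argument.
\begin{proof}
Put $d = \dim V$. For (i), let $L$ be a line bundle, and choose $q = p^e > 1$
with $q \equiv 1 \pmod m$. The binomial series defines an element
$v = u^{1/(q-1)}$ of $\Lambda_d \otimes \QQ$, which satisfies $\psi^e(v) = uv$.
Choose an integer $r > d$ with $rv \in \Lambda_d$. By the theorems of Serre and
Bass, the image of $rv$ in $K_0(V)$ is the class of a bundle $E$ of rank $r$, and
there is an isomorphism $\sigma: F^{e*} E \to E \otimes L$.

Let $M \subseteq E$ be the tautological line bundle on the bundle of lines in
$E$, and let $V'$ be the closed subscheme on which
$\sigma(F^{e*} M) = M \otimes L$. \'Etale locally on $V$ we may trivialize $L$
and then, by Lang's theorem, choose a basis of $E$ fixed by $\sigma$. In this
basis $V'$ is the constant scheme $\PP^{r-1}(\FF_q)$. Hence $V' \to V$ is a
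cover, and on it $L \cong M^{q-1}$.

For (ii), it suffices to treat $x = [L] - 1$. Let $J$ be the ideal $(u-1)$ of
$\Lambda_d$. In the basis $u-1, \dots, (u-1)^d$ of $J$, the map $\psi - 1$ is
triangular, with determinant $D = \prod_{i=1}^d (p^i - 1)$. So
$DJ \subseteq (\psi - 1)J$. If $m$ is a large power of $D$, then $D$ divides
$\binom{m}{i}$ for $1 \leq i \leq d$, whence $u^m - 1 \in (\psi-1)J$. By (i) we
may write $L \cong M^m$ on a cover, and it remains to substitute $[M]$ for $u$.
\end{proof}

We can now weaken the hypothesis in the last assertion of
Corollary~\ref{cor:relative}.

\begin{lemma} \label{lem:section}
Let $V \to S$ be admissible, and suppose that the class of the relative tangent
bundle $T_{V/S}$ is split. Then $V \to S$ has a section on a cover of $S$.
\end{lemma}
\begin{proof}
Let $m$ be the relative dimension. By Lemma~\ref{lem:roots}(ii), after replacing
$V$ by a cover we have
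\[
[T_{V/S}] - m = [F^* G] - [G]
\]
for some vector bundle $G$. Choose $G'$ with $F^* G \oplus G' \cong \calO^N$,
and let $W$ be the total space of $G \oplus G'$. Raising local fibre coordinates
on $G$ to the $p$-th power defines a finite $V$-morphism from $W$ to the total
space of $F^* G \oplus G'$, which is $\AAA^N_V$. So $W \to S$ is admissible.
Moreover,
\[
[T_{W/S}] = [T_{V/S}] + [G] + [G'] = m + N.
\]
By Corollary~\ref{cor:relative}, $W$ has a section on a cover of $S$, and hence
so does $V$.
\end{proof}

\begin{lemma} \label{lem:split}
Let $E$ be a vector bundle of rank $r$ on a smooth affine variety $X$, and let
$Z \subseteq X$ be a closed subscheme, possibly empty, on which $E$ is trivial.
Then on a cover we have
\[
E \cong M_1^p \oplus \cdots \oplus M_r^p,
\]
where the $M_i$ are line bundles which are trivial on the preimage of $Z$.
\end{lemma}
\begin{proof}
We first reduce to a universal case. Write $X = \Spec R$ and $Z = \Spec R/I$, and
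let $P$ be the module of sections of $E$. Lift a trivialization of $P/IP$ and
its inverse to maps $\alpha: R^r \to P$ and $\beta: P \to R^r$, and put
$\eta = 1 - \alpha\beta$. Also choose $\alpha_1: R^s \to P$ and
$\beta_1: P \to R^s$ with $\alpha_1 \beta_1 = 1$. With $N = r+s$, the maps
\[
\alpha' = (\alpha, \eta\alpha_1): R^N \to P, \qquad
\beta' = (\beta(1+\eta), \beta_1 \eta): P \to R^N
\]
satisfy $\alpha'\beta' = (1-\eta)(1+\eta) + \eta^2 = 1$. So $\beta'\alpha'$ is an
idempotent matrix with image isomorphic to $P$. Since $\eta$ vanishes modulo
$I$, this matrix is congruent modulo $I$ to the projection onto the first $r$
coordinates.

Let $B = \GL_N/(\GL_r \times \GL_s)$ be the smooth affine variety of idempotent
$N \times N$ matrices of rank $r$. Let $\calE$ and $\calE'$ be the image and
kernel of the universal idempotent. We have produced a morphism $X \to B$,
constant on $Z$, which pulls $\calE$ back to $E$. It is enough to show that
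$\calE$ is a sum of $p$-th powers of line bundles on a cover $B'$ of $B$. Indeed,
$X \times_B B'$ will then be the required cover, since the preimage of $Z$ maps
to a finite set of reduced points of $B'$.

Next we split $\calE$ on a ramified cover, by slicing as in \cite{kv}. Let
$\Phi \to B$ be the bundle of complete flags in $\calE$, and embed $\Phi$ as a
locally closed subvariety of a projective space. Suppose that
$W \subseteq \Phi$ is smooth and closed, and that all of its fibres over $B$ are
nonempty of pure dimension $j \geq 1$. Containing a given irreducible variety of
positive dimension imposes at least $\delta + 1$ conditions on hypersurfaces of
degree $\delta$. So for $\delta > \dim B$, a general hypersurface $H$ of degree
$\delta$ contains no component of any fibre. The fibres of $W \cap H$ are then
nonempty of pure dimension $j-1$, and $W \cap H$ is smooth by Bertini's theorem.

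Starting from $\Phi$, we arrive in this way at a smooth complete intersection
$Y_1 \subseteq \Phi$ which is finite and surjective over $B$. As $Y_1$ is affine,
$\calE$ is a direct sum of line bundles on it. The classes on $Y_1$ of $\calE'$,
of
\[
T_B \cong \Hom(\calE, \calE') \oplus \Hom(\calE', \calE),
\]
of $T_{\Phi/B}$, and of the normal bundle of $Y_1$ are all split. Hence
$[T_{Y_1}]$ is split. Let $Y$ be the scheme $Y_1$ with its $k$-structure twisted
so that $F: Y \to Y_1$ is a $k$-morphism, and let $\phi: Y \to B$ be the
composite. Then $Y$ is smooth, $\phi$ is finite and surjective, the classes of
$T_Y$ and $\phi^* T_B$ are split, and $\phi^* \calE$ is a sum of $p$-th powers of
line bundles.

To remove the ramification, we move $Y$ by the group. Put $V = \GL_N \times Y$,
and define
\[
\mu: V \to B, \qquad \mu(g,y) = g \phi(y) g^{-1}.
\]
The map $(g,b) \mapsto (gbg^{-1}, b)$ from $\GL_N \times B$ to $B \times B$ is
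smooth and surjective. By base change, so is the map $(g,y) \mapsto (\mu(g,y), y)$
from $V$ to $B \times Y$, and therefore so is $\mu$. Its relative dimension is
$N^2$. On the other hand, $(g,y) \mapsto (g, \mu(g,y))$ is a finite morphism
$V \to \GL_N \times B$, being $\mathrm{id} \times \phi$ followed by an
automorphism. By Noether normalization for $\GL_N$, the morphism $\mu$ is
admissible.

The bundles $\calE$ and $T_B$ are equivariant under $\GL_N$, so their pullbacks
along $\mu$ are isomorphic to the pullbacks of $\phi^* \calE$ and $\phi^* T_B$
from $Y$. In particular,
\[
[T_{V/B}] = N^2 + [T_Y] - [\phi^* T_B]
\]
is split. By Lemma~\ref{lem:section}, some cover $B' \to B$ factors through
$\mu$, and on this cover $\calE$ has the required form.
\end{proof}

By the case $r=1$ of this lemma and Lemma~\ref{lem:roots}(i), a line bundle on a
smooth affine variety has a root of any given order on a cover.

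\subsection*{Step 4: Inseparable covers}

For $n=1$, the sufficiency in (b) follows from (a). So from now on $X$ is smooth,
connected and affine of dimension $n \geq 2$. Whenever we pass to a cover, we
keep only one connected component.

We will use the theorem of Murthy \cite[Theorem~3.8]{mur} that a vector bundle
of rank $n$ on $X$ has a nowhere vanishing section if its top Chern class
vanishes in $\CH^n(X)$. The group $\CH^n(X)$ is torsion-free, by work of Roitman,
Milne and Srinivas; see \cite[\S 1]{kri} for both statements. It is therefore
enough for the top Chern class to vanish in $A^n(X)$.

Write $[C]_n$ for the component of degree $n$ of a class $C \in A^*(X)$, and let
$\psi$ act on $A^i(X)$ as multiplication by $p^i$. We say that $X$ has
\emph{type} $C$ if the total Chern class $c(\Omega_X)$ equals $\psi^e(C)$ for
some $e \in \ZZ$.

\begin{lemma} \label{lem:move}
Suppose that $X$ has type $C$, and that $y \in A^1(X)$ satisfies
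$[C/(1+y)]_n = 0$. Then for either choice of $\epsilon = \pm 1$, there is a
topological cover of $X$ of type
\[
C \cdot \frac{1 + p^{\epsilon} y}{1+y}.
\]
\end{lemma}
\begin{proof}
Applying a power of $\psi$ to $C$ and $y$, we may assume that $C = c(\Omega_X)$.
By Step~3 we may pass to a cover on which $y = c_1(L^{-p})$ for a line bundle
$L$. Then
\[
c_n(\Omega_X \otimes L^p) = \sum_{i=0}^n c_{n-i}(\Omega_X) (-y)^i
= [C/(1+y)]_n = 0,
\]
so $\Omega_X \otimes L^p$ has a nowhere vanishing section.

Take $\epsilon = -1$. By Corollary~\ref{cor:basis}(iii), on a further cover there
is a section $s$ of $L^p$ with $\nabla s$ nowhere zero. Form the usual
inseparable cyclic cover attached to $s$, namely the hypersurface $Y$ defined
by $t^p = s$ in the total space of $L$, where $t$ is the tautological section.
The map $Y \to X$ is a universal homeomorphism. In a local trivialization of
$L$, the differential of $t^p - s$ is $-\nabla s$, so $Y$ is smooth. The
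cotangent bundle of the total space has class $[\Omega_X] + [L^{-1}]$, and the
conormal bundle of $Y$ is $L^{-p}$. Hence
\[
[\Omega_Y] = [\Omega_X] + [L^{-1}] - [L^{-p}],
\]
and $c(\Omega_Y) = C (1 + y/p)/(1+y)$.

Now take $\epsilon = 1$. The nowhere vanishing section gives a decomposition
$\Omega_X \cong L^{-p} \oplus E$. By Lemma~\ref{lem:split} applied to $E$, on a
cover we have
\[
C = (1+y)(1+x_2) \cdots (1+x_n)
\]
with $x_i \in A^1$. Apply the case $\epsilon = -1$ to $x_2, \dots, x_n$ in turn.
The hypothesis holds each time, because a product of $n-1$ linear factors has
no component of degree $n$. The result is a topological cover of type
$(1+y) \prod_i (1 + x_i/p)$. Applying $\psi$, we see that it also has type
$(1+py) \prod_i (1+x_i)$.
\end{proof}

For $y \in A^1(X)$, put
\[
\theta(y) = \frac{1+py}{1+y}.
\]
Lemma~\ref{lem:move} amounts to the following two rules for a variety of type $C$.
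\begin{enumerate}
\item[(U)]
If $[C/(1+y)]_n = 0$, there is a topological cover of type $C\theta(y)$.
\item[(D)]
If $[C/(1+py)]_n = 0$, there is a topological cover of type $C/\theta(y)$.
\end{enumerate}

\subsection*{Step 5: Removing the Chern classes}

By Lemma~\ref{lem:split} and Lemma~\ref{lem:roots}(ii), on a cover of $X$ there
are line bundles $L_i$ and $L'_i$ such that
\[
[\Omega_X] - n = (\psi - 1) \sum_{i=1}^s \bigl( [L'_i] - [L_i] \bigr).
\]
Putting $a_i = c_1(L_i)$ and $b_i = c_1(L'_i)$, we get
\begin{equation} \label{eq:factor}
c(\Omega_X) = \prod_{i=1}^s \frac{\theta(b_i)}{\theta(a_i)}.
\end{equation}
We would like to cancel these factors using (U) and (D). Over
$\overline{\FF}_p$ we can do so at once, as $A^n$ vanishes. In general each use
of a rule is obstructed by a zero-cycle. We will pass this obstruction from each
operation to the next, until all that remains of it is $c_n$. The next lemma
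supplies the classes which carry it. Call two classes \emph{orthogonal} if their
product is zero.

\begin{lemma} \label{lem:orth}
Given $\gamma \in A^n(X)$ and finitely many classes in $A^1(X)$, there is on a
cover a class $z \in A^1$ which is orthogonal to the given classes and satisfies
$z^n = \gamma$.
\end{lemma}
\begin{proof}
Represent the given classes by $\QQ$-divisors supported on a proper closed
subset $Z$. By the moving lemma, for a suitable positive integer $t$ the class
$t^n \gamma/(n-1)!$ is represented by a zero-cycle $\sum m_P [P]$ with integer
coefficients and support disjoint from $Z$. By Serre's theorem, there is a
bundle $E$ of rank $n$ with
\[
[E] = n + \sum m_P [\calO_P].
\]
We have $c_i(E) = 0$ for $0 < i < n$, and $c_n(E) = (-1)^{n-1} t^n \gamma$
\cite[Example~15.3.1]{ful}. The restriction of $E$ to $Z$ has class $n$, and
$\dim Z < n$, so this restriction is trivial by Bass's theorem.

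By Lemma~\ref{lem:split}, on a cover $E$ has a direct summand $M$ of rank one
which is trivial on the preimage of $Z$. Then $c_1(M)$ annihilates every cycle
supported on that preimage. Being a Chern root of $E$, it also satisfies
$c_1(M)^n + (-1)^n c_n(E) = 0$. So $z = c_1(M)/t$ has the required properties.
\end{proof}

Note that if $y, z \in A^1$ are orthogonal, then $1+y+z = (1+y)(1+z)$ and
$\theta(y+z) = \theta(y)\theta(z)$. For $0 \leq j \leq s$, put
\[
C_j = \prod_{i > j} \frac{\theta(b_i)}{\theta(a_i)}.
\]
We claim that for each $j$, there is a topological cover of $X$ of type
$C_j/\theta(w)$, for some $w \in A^1$ orthogonal to all of the $a_i$ and $b_i$.
For $j=0$ this is \eqref{eq:factor}, with $w=0$.

Suppose the claim holds for some $j<s$, and write $C = C_j/\theta(w)$,
$a = a_{j+1}$ and $b = b_{j+1}$. By Lemma~\ref{lem:orth}, on a cover there is a
class $z$, orthogonal to $w$ and to all of the $a_i$ and $b_i$, with
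\[
(-z)^n = -\left[ \frac{C}{1+a+w} \right]_n.
\]
Then $z$ annihilates the components of positive degree of $C/(1+a+w)$, so
\[
\left[ \frac{C}{1+a+w+z} \right]_n
= \left[ \frac{C}{1+a+w} \right]_n + (-z)^n = 0.
\]
Rule (U) with $y = a+w+z$ now yields a topological cover of type
\[
C' = C\,\theta(a)\theta(w)\theta(z) = C_{j+1}\,\theta(b)\theta(z).
\]
In the same way, choose on a cover a class $w'$, orthogonal to $z$ and to all of
the $a_i$ and $b_i$, with
\[
(-pw')^n = -\left[ \frac{C'}{1+pb+pz} \right]_n.
\]
Then rule (D) applies with $y = b+z+w'$, and yields a topological cover of type
\[
\frac{C'}{\theta(b)\theta(z)\theta(w')} = \frac{C_{j+1}}{\theta(w')}.
\]
This proves the claim.

Taking $j=s$, we obtain a topological cover of type $1/\theta(w)$. We now use the
hypothesis $c_n(X) = 0$ for the first time. By \eqref{eq:euler}, it implies that
\[
0 = \left[ \frac{1+w}{1+pw} \right]_n = (1-p)(-p)^{n-1} w^n,
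\]
so $w^n = 0$. The hypothesis of rule (U) for $C = 1/\theta(w)$ and $y=w$ is that
$(-pw)^n = 0$, and so it holds. We thus arrive at a topological cover of $X$ of
type $1$, that is, one whose rational Chern classes all vanish. By part (a), some
connected cover $Y$ of this variety is a cover of $\AAA^n$. Since $Y \to X$ is a
topological cover, this proves Theorem~\ref{thm:main}(b).

To deduce Corollary~\ref{cor:finite}, let $k$ be algebraic over $\FF_p$; we may
assume that the common dimension $n$ is positive. Every closed point of $X_i$
lies on an affine curve, whose normalization has torsion Picard group. Hence
$A^n(X_i) = 0$, and part (b) applies. A connected cover does not change the
universal cover, and replaces the fundamental group by an open subgroup. A
universal homeomorphism changes neither the fundamental group nor the perfection
of the universal cover. Comparing each $X_i$ with $\AAA^n_k$ gives the corollary.

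\section{Remarks}

In Kedlaya's theorem a prescribed divisor is sent into the hyperplane $H$ at
infinity, but the preimage of $H$ is in general larger. Theorem~\ref{thm:main}
allows the preimage to be prescribed exactly, at the cost of a topological
cover. Let $k$ be algebraically closed, let $\overline{X}$ be a normal connected
projective $n$-fold, and let $D$ be an ample effective Cartier divisor whose
complement $X$ is smooth, with $c_n(X) = 0$. Take $Y$ as in (b), with \'etale
coordinates $g_1, \dots, g_n$, and let $\overline{Y}$ be the normalization of
$\overline{X}$ in $Y$. Choose sections $s_0, \dots, s_n$ of some $\calO(mD)$
without common zero, such that $s_0$ has divisor $mD$. If $q$ is a large power of
$p$, each $g_i s_0^q$ extends to $\overline{Y}$ and vanishes over $D$. So
\[
(s_0^q : s_1^q + g_1 s_0^q : \cdots : s_n^q + g_n s_0^q)
\]
defines a finite morphism $\overline{Y} \to \PP^n$. It is \'etale over $\AAA^n$,
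and the preimage of $H$ is, as a set, precisely the preimage of $D$.

Over $\overline{\FF}_p$, Corollary~\ref{cor:finite} has a converse; compare
\cite{ach}, where the groups $\pi_1(\AAA^n)$ are shown to be pairwise
nonisomorphic. Let $\ell \neq p$ be a prime. Since connected affine varieties are
$K(\pi,1)$ spaces, Artin's vanishing theorem bounds the $\ell$-cohomological
dimension of $\pi_1(\AAA^n)$ by $n$. Equality holds because $\mathbb{G}_m^n$ is a
cover of $\AAA^n$, and a finite cohomological dimension is inherited by open
subgroups. Thus two smooth connected affine varieties over $\overline{\FF}_p$
have commensurable fundamental groups if and only if they have the same
dimension.

Over larger fields the condition in (b) can fail. For example, let $C$ be a
smooth projective curve of genus $g \geq 2$ over $\overline{\FF}_p$, and let
$P \in C(k)$ be a point not defined over $\overline{\FF}_p$. Then
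$K_C - (2g-2)P$ is not torsion, so $c_1(C_k \setminus \{P\}) \neq 0$.

Our arguments rely on Frobenius throughout, and they do not address the
characteristic zero question at the end of \cite{ked1}. They also leave open the
comparison of two varieties whose Chern classes are nonzero. If smooth connected
affine varieties $X_1$ and $X_2$ have a common cover, then there is a smooth
variety, finite and surjective over both, on which their rational Chern classes
agree. Theorem~\ref{thm:main}(a) gives the converse when $X_2 = \AAA^n$. Does the
converse hold in general?

\end{document}
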